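\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\tv}{\operatorname{tv}}
\newcommand{\hel}{\operatorname{hel}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title{Cutoff for probabilistic cellular automata\\ throughout the Dobrushin regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

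\begin{document}
\maketitle

\begin{abstract}
We study convergence to equilibrium for finite probabilistic cellular
automata, updated synchronously, asynchronously or in continuous time.
Suppose that the row and column sums of Dobrushin's influence matrix are
bounded by a constant less than one, and that the corresponding matrix of
Hellinger influences has bounded norm. The second condition is automatic if
the degrees are bounded or the rules are uniformly positive. We prove that,
from every initial state, the total variation distance to equilibrium falls
from near one to near zero in a window of bounded length. No reversibility,
monotonicity or condition on the geometry is required. In particular, Glauber
dynamics has cutoff on arbitrary graphs of maximum degree $\Delta$ for proper
colourings with more than $2\Delta$ colours, and for the Potts and hard-core
models under Dobrushin's condition. An example shows that cutoff can fail
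without the Hellinger bound. The proof uses exchangeable pairs to obtain a
dimension-free bound on the maximal correlation between past and future.
\end{abstract}

\section{Introduction}

Many stochastic models consist of a large number of sites, each of which
repeatedly draws a new state from a law determined by the states of the
others. When the sites move together, the model is a \emph{probabilistic
cellular automaton}. These are used for systems out of equilibrium, neural
networks and epidemics \cite{LMS,LN}. When the sites move one at a time, the
same description covers the Glauber dynamics of spin systems. The basic
criterion for ergodicity, due to Dobrushin and Vasershtein \cite{Dob,Vas}, is
that the total influence between a site and the rest of the system be less
than one. It implies that a system of $n$ sites is close to equilibrium after
a time $O(\log n)$. We ask whether this convergence is abrupt, that is,
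whether there is a \emph{cutoff} \cite{AD,Dia}.

Let $\mathcal{A}$ be a finite set of spins and let $\Omega=\mathcal{A}^n$.
Each site $i$ has a \emph{local rule}, which assigns to every $x\in\Omega$ a
probability distribution $q_i(\cdot\mid x)$ on $\mathcal{A}$. Fix
$h\in(0,1]$. In one step from the state $x$, the sites act independently.
With probability $h$, site $i$ is \emph{updated} and draws a new spin from
$q_i(\cdot\mid x)$. Otherwise it keeps the spin $x_i$. A step takes $h$ units
of time, so we obtain a Markov chain $X_t$, $t=0,h,2h,\dots$. The case $h=1$
is the synchronous automaton. We also allow $h=0$, by which we mean the
continuous-time chain in which each site is updated at rate one. If
$q_i(\cdot\mid x)$ is the conditional law of the $i$th spin under a Gibbs
measure, then $h=0$ gives the heat-bath Glauber dynamics.

For distributions $p,p'$ on a finite set, write
$\tv(p,p')=\frac12\|p-p'\|_1$ and $\hel(p,p')=\|\sqrt p-\sqrt{p'}\|_2$. Define
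two $n\times n$ matrices by
\[
C_{ij}=\max \tv\bigl(q_i(\cdot\mid x),q_i(\cdot\mid x')\bigr),\qquad
H_{ij}=\max \hel\bigl(q_i(\cdot\mid x),q_i(\cdot\mid x')\bigr),
\]
the maxima being over $x,x'$ that agree off the site $j$. Throughout, we
assume Dobrushin's condition for both rows and columns: for some
$\kappa\in(0,\frac12]$,
\begin{equation}\label{eq:D}
\max_i\sum_j C_{ij}\le 1-\kappa,\qquad \max_j\sum_i C_{ij}\le 1-\kappa .
\end{equation}
Let $M=\|H\|$ be the operator norm of $H$ on $\ell^2$. We do not need $M$ to
be small, and it will enter only through its logarithm. As shown in
Appendix~\ref{app}, under \eqref{eq:D},
\begin{equation}\label{eq:M}
M\le
\begin{cases}
\sqrt{2\Delta} & \text{if each row and column of $C$ has at most $\Delta$
non-zero entries,}\\
1/\sqrt{2\eta} & \text{if $q_i(\sigma\mid x)\ge\eta$ for all $i,\sigma,x$.}
\end{cases}
\end{equation}

Under \eqref{eq:D} the chain has a unique stationary law $\pi$, which in
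general has no explicit form. Put
\[
d_x(t)=\tv\bigl(\Prob_x(X_t\in\cdot),\pi\bigr),\qquad
t_x(\varepsilon)=\min\{t: d_x(t)\le\varepsilon\},\qquad
\tmix(\varepsilon)=\max_x t_x(\varepsilon).
\]
A sequence of chains has cutoff if
$\tmix(\varepsilon)/\tmix(1-\varepsilon)\to1$ for every
$\varepsilon\in(0,\frac12)$.

A general principle proposed by Peres (see \cite[Chapter 18]{LP}) predicts
cutoff for contractive Glauber dynamics on any graph. Lubetzky and Sly
\cite{LS17} discuss this problem. Mean-field Ising and Potts models were
treated using their symmetry \cite{Cuff,DLP,LLP}. Lubetzky and Sly proved
cutoff for the Ising model on lattices \cite{LS13,LS16} and for general spin
systems at sufficiently high temperature on graphs of subexponential growth
\cite{LS14}. On arbitrary graphs of maximum degree $\Delta$, their method of
information percolation gives cutoff for the Ising model when
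$\beta<c/\Delta$, for a small absolute constant $c$ \cite{LS17}. The noisy
voter model, which has an exact dual, was treated in \cite{CPS}. A different
line of work derives cutoff from curvature \cite{PS25,Sal}. Closest to the
present paper is the criterion of Pedrotti and Salez \cite{PS26}, which bounds
the window by a Poincar\'e constant for the laws of the chain out of
equilibrium. That constant is controlled by Bakry--\'Emery curvature, which is
positive for sufficiently weak interactions. We know of no such control under
\eqref{eq:D}, and to our knowledge cutoff in this whole regime has remained
open, even for reversible dynamics on graphs of bounded degree.

Our main result is the following.

\begin{theorem}\label{thm:main}
There is a universal constant $c$ such that, under \eqref{eq:D}, for every
$h\in[0,1]$, $x\in\Omega$ and $\varepsilon\in(0,\frac12)$,
\begin{equation}\label{eq:window}
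t_x(\varepsilon)-t_x(1-\varepsilon)\le
\frac{c}{\kappa}\log\frac{1+M}{\kappa\varepsilon}.
\end{equation}
\end{theorem}

The bound does not involve $n$, the number of spins, or $h$. Since it is
uniform in $x$, it also holds for the maximum of $t_x$ over any set of initial
states.

\begin{corollary}\label{cor:cutoff}
Consider a sequence of chains satisfying \eqref{eq:D}. If
$\kappa^{-1}\log\{(1+M)/\kappa\}=o(\tmix(\frac12))$, then there is cutoff. In
particular, suppose that $\kappa$ is fixed and that either condition in
\eqref{eq:M} holds with a fixed constant. Then the window is bounded, and
there is cutoff whenever $\tmix(\frac12)\to\infty$.
\end{corollary}

The last proviso is needed because a synchronous automaton can reach
equilibrium in one step. For the usual spin systems it always holds.

\begin{corollary}\label{cor:glauber}
Fix $\Delta\ge2$, and take any sequence of graphs with $n\to\infty$ vertices
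and maximum degree at most $\Delta$. The continuous-time heat-bath Glauber
dynamics has cutoff at a time of order $\log n$, with a window of order at
most one, for each of the following models with fixed parameters:
\begin{enumerate}
\item[(a)] proper $q$-colourings, with $q>2\Delta$;
\item[(b)] the $q$-state Potts model, $q\ge2$, with edge weights
$\exp(\beta\ind\{x_i=x_j\})$ and $\Delta\tanh(|\beta|/2)<1$;
\item[(c)] the hard-core model with fugacity $0<z<1/(\Delta-1)$.
\end{enumerate}
\end{corollary}

The threshold in \eqref{eq:D} cannot be raised in general. For the
Curie--Weiss model, \eqref{eq:D} holds uniformly in $n$ at every $\beta<1$,
and there is no cutoff at $\beta=1$ \cite{DLP}. Nor can the Hellinger bound be
omitted.

\begin{proposition}\label{prop:counter}
There is a sequence of synchronous automata with two spins and $3n$ sites
which satisfy \eqref{eq:D} with $\kappa=3/8$ and have no cutoff. For these,
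$M\le\sqrt{6n}$, and $\tmix(\varepsilon)-\tmix(1-\varepsilon)$ has order
$\log n$ for each sufficiently small $\varepsilon$.
\end{proposition}

Thus the order $\log M$ in \eqref{eq:window} is best possible. We do not
identify the location or the profile of the cutoff, and we do not treat
systems that satisfy only one of the two inequalities in \eqref{eq:D}.

Theorem~\ref{thm:main} follows from a decorrelation inequality. The classical
coupling argument controls functions that are Lipschitz in the Hamming metric,
and loses a power of $n$ for general functions. We show that no such loss is
necessary. Write $\sd$ for standard deviation.

\begin{theorem}\label{thm:decor}
There is a universal constant $c_0$ with the following property. Assume
\eqref{eq:D}, and let $X_0$ be deterministic or have law $\pi$. Then, for all
times $t,s$ and all $f,g:\Omega\to\mathbb{R}$,
\begin{equation}\label{eq:decor}
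\bigl|\cov\bigl(f(X_t),g(X_{t+s})\bigr)\bigr|
\le \rho(s)\,\sd f(X_t)\,\sd g(X_{t+s}),\qquad
\rho(s)=c_0\frac{(1+M)^4}{\kappa^3}\,e^{-\kappa s/4}.
\end{equation}
\end{theorem}

The paper is organised as follows. In \S\ref{sec:spread} we couple many
perturbed copies of the chain to a single trajectory, and estimate how much
their sets of disagreement overlap. In \S\ref{sec:pairs} we use one such copy
for each site and each past step to prove Theorem~\ref{thm:decor}. In
\S\ref{sec:equil} we deduce Theorem~\ref{thm:main} and give a lower bound on
the mixing time. Finally, \S\ref{sec:appl} treats pair interactions
(Example~\ref{ex:pair}), hard constraints (Example~\ref{ex:hard}) and the
automaton of Proposition~\ref{prop:counter} (Example~\ref{ex:counter}).

\section{The spread of disagreements}\label{sec:spread}

In this section and the next, $h>0$ and time is counted in steps, so that
$X_u$ is the state after $u$ steps. We write $\|\cdot\|$ for the Euclidean
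norm and the corresponding operator norm, $\ind_D$ for the indicator vector of
a set of sites $D$, and $\ind_i$ for $\ind_{\{i\}}$. Inequalities between
vectors are entrywise. Put
\[
A=(1-h)I+hC,\qquad B=I+3H,\qquad \lambda=1-h\kappa,\qquad b=1+3M.
\]
Then $\frac12\le\lambda<1$. The row and column sums of $A$ are at most
$\lambda$, so $\|A\|\le\lambda$. Also $\|B\|\le b$.

As in disagreement percolation \cite{BM}, we enclose the sites at which two
copies differ in a random set with a simple law. The \emph{cluster chain} is
the Markov chain $(D_k)$ on sets of sites in which, given $D_k$, the sites $i$
belong to $D_{k+1}$ independently, with probabilities $(A\ind_{D_k})_i$. The
empty set is absorbing. Our first lemma gives the coupling at one site. Part
(c), which limits what the new spin reveals about the cluster, is where the
Hellinger influences enter.

\begin{lemma}\label{lem:site}
Let $x,x'\in\Omega$ agree outside a set $D$, and let $i$ be a site. There is a
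random vector $(U,\sigma,\sigma',\chi)$ in
$\{0,1\}\times\mathcal{A}^2\times\{0,1\}$ with the following properties.
\begin{enumerate}
\item[(a)] $(U,\sigma)$ has the law of the update indicator and the new spin
at $i$ in a step from $x$. Interchanging $x$ and $x'$ has the effect, in law,
of interchanging $\sigma$ and $\sigma'$.
\item[(b)] $\sigma=\sigma'$ whenever $\chi=0$, and $\E\chi=(A\ind_D)_i$.
\item[(c)] $\sd\bigl(\E[\chi\mid U,\sigma]\bigr)\le\sqrt h\,(B\ind_D)_i$.
\item[(d)] $\var\chi\le h\,((I+C)\ind_D)_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=q_i(\cdot\mid x)$, $p'=q_i(\cdot\mid x')$ and $r=(C\ind_D)_i<1$.
Changing one site of $D$ at a time gives $\tv(p,p')\le r$ and
$\hel(p,p')\le(H\ind_D)_i$. Put
\[
\gamma=\frac{1-r}{1-\tv(p,p')}\le1,\qquad m=\gamma\,(p\wedge p'),
\]
so that $m$ has mass $1-r$. Let $U$ be Bernoulli with mean $h$. If $U=0$, set
$(\sigma,\sigma',\chi)=(x_i,x_i',\ind_D(i))$. If $U=1$, then with probability
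$1-r$ set $\chi=0$ and draw $\sigma=\sigma'$ from $m/(1-r)$. With the
remaining probability $r$, set $\chi=1$ and draw $\sigma,\sigma'$
independently from $(p-m)/r$ and $(p'-m)/r$. Parts (a) and (b) are clear, and
(d) follows from $\var\chi\le\E(\chi-\ind_D(i))^2=h|r-\ind_D(i)|$.

On $\{U=1\}$ we have
$\E[\chi\mid U,\sigma]=1-\gamma+\gamma(1-p'(\sigma)/p(\sigma))_+$. Given
$U=1$, this has mean $r$ and variance at most
\[
\sum_{\sigma:\,p(\sigma)>p'(\sigma)}
\frac{(p(\sigma)-p'(\sigma))^2}{p(\sigma)}\le4\hel(p,p')^2,
\]
because $(\sqrt p+\sqrt{p'})^2\le4p$ where $p>p'$. Hence
\[
\var\bigl(\E[\chi\mid U,\sigma]\bigr)
\le4h(H\ind_D)_i^2+h(1-h)(r-\ind_D(i))^2 .
\]
Since $\tv\le\hel$, we have $|r-\ind_D(i)|\le((I+H)\ind_D)_i$, and (c)
follows.
\end{proof}

Let $W_{i,u}=(U_{i,u},X_u(i))$ record the update indicator and the new spin of
site $i$ at step $u$. A \emph{shadow} is a process $(X^e_u,D^e_u)$, defined
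from some step of birth onwards, such that $X^e_u$ agrees with $X_u$ outside
$D^e_u$. Any finite family of shadows, indexed by $e$, is evolved as follows.
Given the past $\G_u$ of the whole construction, the sites act independently.
At site $i$ we first draw $W_{i,u+1}$ according to the original chain. Then,
independently for each living shadow $e$, we draw $(X^e_{u+1}(i),\chi^e_i)$
from the conditional law of $(\sigma',\chi)$ given $(U,\sigma)=W_{i,u+1}$ in
Lemma~\ref{lem:site}, applied to $(X_u,X^e_u,D^e_u)$. We set
$D^e_{u+1}=\{i:\chi^e_i=1\}$.

The shadows have no effect on $X$. With respect to $(\G_u)$, each triple
$(X,X^e,D^e)$ is a Markov chain whose transition kernel is symmetric in the
first two coordinates, and each $D^e$ is a cluster chain. Different clusters
are dependent, because they share the variables $W_{i,u}$.

\begin{lemma}\label{lem:cluster}
For the cluster chain, let $V_k(D)=\Prob(D_k\ne\emptyset\mid D_0=D)$.
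\begin{enumerate}
\item[(a)] If $D_0=D$, then $\E\ind_{D_k}=A^k\ind_D$ and
$\E|D_k|\le\lambda^k|D|$.
\item[(b)] $0\le V_k(D\cup\{i\})-V_k(D)\le\lambda^k$ for all $D$ and $i$.
\item[(c)] If $D_0=\{i\}$, then $\E\bigl[|D_k|\ind_{D_k}\bigr]\le G_k\ind_i$,
where $G_0=I$ and $G_k=A^k+\kappa^{-1}(I+C)A^{k-1}$ for $k\ge1$. Moreover,
$\|G_k\|\le5\lambda^k/\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by induction. For (b), drive the chains from $D$ and
$D\cup\{i\}$ by the same uniform variables. The first stays inside the second,
and by (a) their expected sizes at step $k$ differ by at most $\lambda^k$.

For (c), let $z_k=\E[(|D_k|-1)\ind_{D_k}]$, so that $z_0=0$. By the
conditional independence of the sites,
\[
z_{k+1}(j)=\E\sum_{l,l'\in D_k}A_{jl}\sum_{j'\ne j}A_{j'l'} .
\]
The terms with $l\ne l'$ contribute at most $\lambda(Az_k)_j$. For $l=l'$ we
have $A_{jl}\sum_{j'\ne j}A_{j'l}\le h(I+C)_{jl}$. Indeed, if $l=j$ the sum is
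at most $h$, while if $l\ne j$ then $A_{jl}=hC_{jl}$, and in both cases the
other factor is at most one. Thus
$z_{k+1}\le\lambda Az_k+h(I+C)A^k\ind_i$. Since $A$ commutes with $C$ and
$h\sum_{k\ge0}\lambda^k=1/\kappa$, iteration gives
$z_k\le\kappa^{-1}(I+C)A^{k-1}\ind_i$. Finally,
$\|G_k\|\le\lambda^k(1+4/\kappa)\le5\lambda^k/\kappa$.
\end{proof}

The main estimate of this section concerns the overlap of two clusters. A
direct recursion for second moments would pay for their dependence at every
step, and would work only for small $M$. We pay once, when the pair departs
from an independent pair, and afterwards use only the contraction of one of
the two clusters.

\begin{proposition}\label{prop:overlap}
There are deterministic matrices $K_m$, $m\ge0$, with non-negative entries and
\[
\|K_m\|\le L\lambda^m,\qquad L=41\,b^2/\kappa^2,
\]
such that, if $e\ne e'$ are shadows alive at step $u$ and $D^e_u=\{i\}$, then
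\[
\E\bigl[\,|D^e_{u+m}\cap D^{e'}_{u+m}|\;\big|\;\G_u\bigr]
\le\bigl\langle K_m\ind_i,\ind_{D^{e'}_u}\bigr\rangle .
\]
\end{proposition}

\begin{proof}
Condition on $\G_u$, and write $D_k=D^e_{u+k}$ and $D'_k=D^{e'}_{u+k}$. Let
$\chi_j,\chi_j'$ be the indicators of $j\in D_{k+1}$ and $j\in D'_{k+1}$.
Given $\G_{u+k}$, these pairs are independent over $j$, and $\chi_j,\chi'_j$
are independent given $W_{j,u+k+1}$. By Lemma~\ref{lem:site}(c), their
conditional covariance $c_j$ therefore satisfies
\begin{equation}\label{eq:cj}
|c_j|\le h\,(B\ind_{D_k})_j\,(B\ind_{D'_k})_j .
\end{equation}

Using extra randomness, independent over sites and steps, construct a third
process $\hat D$ with $\hat D_0=D_0'$. If $\hat D_k\ne D_k'$, let $\hat D$ take
an independent step of the cluster chain. If $\hat D_k=D_k'$, obtain the
indicator $\hat\chi_j$ of $j\in\hat D_{k+1}$ by maximally coupling,
conditionally on $\chi_j$, the variable $\chi_j'$ with a Bernoulli variable of
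mean $(A\ind_{D_k'})_j$. Then, given the past, $\hat\chi_j$ is independent of
$\chi_j$, and $\hat\chi_j\ne\chi_j'$ with probability $2|c_j|$, since each
value of $\chi_j$ contributes $|c_j|$. In both cases $(D,\hat D)$ moves
according to the product of two cluster kernels. So $D$ and $\hat D$ are
independent cluster chains.

Let $F_{k,j}$ be the event that $\hat D_k=D_k'$ and $\hat\chi_j\ne\chi'_j$. If
none of these events occurs for $k<m$, then $\hat D_m=D_m'$. Hence
\begin{equation}\label{eq:split}
|D_m\cap D_m'|\le|D_m\cap\hat D_m|
+\sum_{k=0}^{m-1}\sum_j|D_m|\,\ind\{F_{k,j}\}.
\end{equation}
Given everything up to step $k+1$, the mean of $|D_m|$ is at most
$\lambda^{m-k-1}|D_{k+1}|$. Next, $|D_{k+1}|\le1+\sum_{l\ne j}\chi_l$. Given
everything up to step $k$, this last sum is independent of $F_{k,j}$ and has
mean at most $|D_k|$. As $c_j=0$ when $D_k$ is empty, we may replace $1+|D_k|$
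by $2|D_k|$. By \eqref{eq:cj},
\[
\sum_j\E\bigl[|D_m|\ind\{F_{k,j}\}\bigr]
\le4h\lambda^{m-k-1}\,
\E\bigl[|D_k|\,\langle B\ind_{D_k},B\ind_{\hat D_k}\rangle\bigr].
\]
Now take expectations in \eqref{eq:split}, using the independence of $D$ and
$\hat D$ and Lemma~\ref{lem:cluster}. This proves the stated inequality with
\[
K_m=(A^m)^\top A^m
+4h\sum_{k=0}^{m-1}\lambda^{m-k-1}(A^k)^\top B^\top B\,G_k .
\]
Finally,
$\|K_m\|\le\lambda^{2m}+20hb^2\kappa^{-1}\sum_{k\ge0}\lambda^{m+k-1}
\le(1+40b^2\kappa^{-2})\lambda^m$.
\end{proof}

\section{Exchangeable pairs for cellular automata}\label{sec:pairs}

We now prove Theorem~\ref{thm:decor}. Write a function of the past as a sum of
martingale differences, one for each site and step. Each difference can be
represented by resampling one variable, which gives birth to a shadow. By
antisymmetry, a shadow that has died contributes nothing to the covariance
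with the future, so the sum may be thinned to the few shadows that survive.
It remains to show that the thinned sum has a small second moment.

The use of antisymmetric functions of exchangeable pairs goes back to Stein
\cite{Ste}, and coordinatewise resampling is used in this way by Chatterjee
\cite{Cha}. The principle that rarely relevant variables are weakly correlated
with the output appears in the revealment inequality of Schramm and Steif
\cite{SS}.

\subsection{A covariance identity}

Fix a deterministic $X_0$ and integers $1\le\ell\le N$, and let
$\varphi=f(X_\ell)$. Order the pairs $e=(i,u)$, $1\le i\le n$,
$1\le u\le\ell$, first by $u$ and then by $i$. Write $i(e)$ and $u(e)$ for the
coordinates of $e$. Put
\[
\varphi_e(w)=\E\bigl[\varphi\mid (W_{e'})_{e'<e},\ W_e=w\bigr].
\]
At step $u$, along with $W_e$, draw a conditionally independent copy $W_e'$
given $X_{u-1}$, using fresh randomness, and include it in $\G_u$. Define
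\[
a_e=\varphi_e(W_e)-\varphi_e(W'_e).
\]
The conditional law of $W_e$ given its predecessors depends only on $X_{u-1}$.
So the conditional mean of $a_e$, given all the unprimed variables $W$, is the
$e$th difference of the Doob martingale of $\varphi$. The $a_e$ are themselves
martingale differences, with twice the second moments, and so
\begin{equation}\label{eq:suma}
\sum_e\E a_e^2=2\var\varphi .
\end{equation}
At step $u$ we also start a shadow $e$. It has $D^e_u=\{i\}$, and $X^e_u$ is
obtained from $X_u$ by putting the spin of $W'_e$ at site $i$.

\begin{lemma}\label{lem:identity}
For every $g:\Omega\to\mathbb{R}$,
\[
\cov\bigl(\varphi,g(X_N)\bigr)=\E\bigl[S\,g(X_N)\bigr],\qquad\text{where }
S=\sum_e a_e\ind\{D^e_N\ne\emptyset\}.
\]
\end{lemma}

\begin{proof}
By the remarks above, the covariance equals $\sum_e\E[a_e\,g(X_N)]$. Fix
$e=(i,u)$. By the Markov property of the triple $(X,X^e,D^e)$,
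\[
\E\bigl[g(X_N)\ind\{D^e_N=\emptyset\}\mid\G_u\bigr]=\Gamma(X_u,X_u^e)
\]
for a deterministic function $\Gamma$. This function is symmetric, because the
kernel of the triple is symmetric and $X_N=X^e_N$ on $\{D^e_N=\emptyset\}$.
Given the variables $W$ of the earlier steps and the $W_{j,u}$ with $j\ne i$,
the pair $(W_e,W_e')$ is exchangeable. Exchanging it reverses the sign of
$a_e$ and interchanges $X_u$ with $X^e_u$. Hence
$\E[a_e\Gamma(X_u,X^e_u)]=0$.
\end{proof}

\subsection{The crowding of shadows}

Shadows that occupy the same sites may survive together. To control this,
define random vectors and numbers
\[
Y_v=\sum_{e:\,u(e)\le v}|a_e|\,\ind_{D^e_v},\qquad
\alpha_u=\bigl(|a_{(i,u)}|\bigr)_{i=1}^n,\qquad
y_v^2=\E\|Y_v\|^2,\qquad x_u^2=\E\|\alpha_u\|^2,
\]
with $Y_0=0$, and $\alpha_u=0$ for $u>\ell$. Introduce the weights
$\omega_u=\lambda^{(\ell-u)/2}$, and put
\[
\mathcal{X}^2=\sum_{u=1}^{\ell}\omega_ux_u^2,\qquad
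\mathcal{Y}^2=h\sum_{v=1}^N\omega_vy_v^2 .
\]
By \eqref{eq:suma} and the inequality $1-\sqrt\lambda\ge h\kappa/2$,
\begin{equation}\label{eq:weights}
\mathcal{X}^2\le2\var\varphi,\qquad
h\sum_{v\ge u}\lambda^{v-u}\omega_v\le\frac{2}{\kappa}\,\omega_u .
\end{equation}

\begin{lemma}\label{lem:crowd}
We have $\mathcal{Y}\le30\,Lb\,\kappa^{-1}\mathcal{X}$.
\end{lemma}

\begin{proof}
Expand $\|Y_v\|^2=\sum_{e,e'}|a_e||a_{e'}|\,|D^e_v\cap D^{e'}_v|$. Use
Lemma~\ref{lem:cluster}(a) for the diagonal terms. For each other term, apply
Proposition~\ref{prop:overlap} at the later of the two births, when both
coefficients are already known. This gives
\begin{equation}\label{eq:y1}
y_v^2\le\sum_{u=1}^v
\Bigl\{\lambda^{v-u}x_u^2+2\,\E\langle K_{v-u}\alpha_u,Y_u\rangle\Bigr\}.
\end{equation}
We claim that, for any deterministic matrix $K$ with non-negative entries,
\begin{equation}\label{eq:birth}
\E\langle K\alpha_u,Y_u\rangle\le\|K\|\bigl(x_u^2+6b\sqrt h\,x_uy_{u-1}\bigr).
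\end{equation}

To see this, let $u\le\ell$ and write $Y_u=\alpha_u+Y_u^-$, where $Y^-_u$
comes from the shadows born before step $u$. The part $\alpha_u$ gives the
first term of \eqref{eq:birth}. For the other part, work conditionally on
$\G_{u-1}$, and abbreviate $Y=Y_{u-1}$. Let $Z$ be the conditional mean of
$Y_u^-$ given all the $W_{j,u}$ and $W'_{j,u}$. These variables determine
$\alpha_u$, so we may replace $Y_u^-$ by $Z$. The coordinate $Z_j\ge0$ is a
function of $W_{j,u}$ alone. By Lemma~\ref{lem:site}(b,c),
\[
\E Z_j=(AY)_j,\qquad \sd Z_j\le\sqrt h\,(BY)_j,
\]
and therefore $(\E\|Z\|^2)^{1/2}\le(1+b)\|Y\|$.

Let $J_i$ be the indicator that at least one of $W_{i,u},W'_{i,u}$ is an
update. Then $\E J_i\le2h$, the variable $J_i$ is independent of
$(Z_j)_{j\ne i}$, and $\alpha_u(i)=0$ when $J_i=0$. Separate the term $j=i$ in
$(K^\top Z)_i=\sum_jK_{ji}Z_j$, and use $K_{ii}\le\|K\|$. Minkowski's
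inequality gives
\begin{align*}
\Bigl(\sum_i\E\bigl[J_i(K^\top Z)_i^2\bigr]\Bigr)^{1/2}
&\le\sqrt{2h}\,\bigl(\E\|K^\top Z\|^2\bigr)^{1/2}
+\|K\|\bigl(\sqrt{2h}\,\|AY\|+\sqrt h\,\|BY\|\bigr)\\
&\le\sqrt h\,\|K\|\,\|Y\|\,\bigl\{\sqrt2(1+b)+\sqrt2+b\bigr\}
\le6b\sqrt h\,\|K\|\,\|Y\|.
\end{align*}
Since $\langle K\alpha_u,Z\rangle=\sum_i\alpha_u(i)J_i(K^\top Z)_i$, the
Cauchy--Schwarz inequality, applied conditionally and then unconditionally,
proves \eqref{eq:birth}.

Combining \eqref{eq:y1} and \eqref{eq:birth}, we obtain
\[
y_v^2\le L\sum_{u=1}^v\lambda^{v-u}
\bigl(3x_u^2+12b\sqrt h\,x_uy_{u-1}\bigr).
\]
Multiply by $h\omega_v$ and sum over $v$. By \eqref{eq:weights}, the
Cauchy--Schwarz inequality and $\omega_u\le\sqrt2\,\omega_{u-1}$,
\[
\mathcal{Y}^2\le\frac{2L}{\kappa}
\bigl(3\mathcal{X}^2+12\cdot2^{1/4}b\,\mathcal{X}\mathcal{Y}\bigr)
\le R\,\bigl(6\mathcal{X}^2+29\mathcal{X}\mathcal{Y}\bigr),
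\qquad R=\frac{Lb}{\kappa}\ge1 .
\]
As $\mathcal{Y}$ is finite, this forces $\mathcal{Y}\le30R\mathcal{X}$.
\end{proof}

\subsection{The decorrelation inequality}

\begin{proof}[Proof of Theorem~\ref{thm:decor}]
Each $D^e$ is a cluster chain with respect to $(\G_u)$, so $V_{N-u}(D_u^e)$ is
a martingale from step $u(e)$ onwards. Its final value is
$\ind\{D^e_N\ne\emptyset\}$. Thus $S=S_0+\sum_{u=1}^{N-1}S_u$, where
\[
S_0=\sum_ea_eV_{N-u(e)}(\{i(e)\}),\qquad
S_u=\sum_{e:\,u(e)\le u}a_e
\bigl\{V_{N-u-1}(D^e_{u+1})-V_{N-u}(D^e_u)\bigr\},
\]
and $S_1,\dots,S_{N-1}$ are martingale differences. In $S_0$, the $a_e$ are
orthogonal and their coefficients are deterministic and at most
$\lambda^{N-\ell}$. So, by \eqref{eq:suma},
\begin{equation}\label{eq:S0}
\E S_0^2\le2\lambda^{2(N-\ell)}\var\varphi .
\end{equation}

Fix $u\ge1$ and condition on $\G_u$. Then $S_u$ is a function of the $n$
independent blocks $(W_{i,u+1},(\chi^e_i)_e)$. If all blocks but the $i$th are
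fixed, Lemma~\ref{lem:cluster}(b) shows that $S_u$ is a constant plus
$\sum_ea_e\beta_e\chi^e_i$, with $|\beta_e|\le\lambda^{N-u-1}$. The
$\chi^e_i$ are independent given $W_{i,u+1}$. Hence, by the law of total
variance and Lemma~\ref{lem:site}(c,d),
\begin{align*}
\var\Bigl(\sum_ea_e\beta_e\chi_i^e\Bigr)
&\le\sum_ea_e^2\beta_e^2\var\chi^e_i
+\Bigl(\sum_e|a_e\beta_e|\,\sd\bigl(\E[\chi^e_i\mid W_{i,u+1}]\bigr)\Bigr)^2\\
&\le h\lambda^{2(N-u-1)}
\Bigl\{\sum_ea_e^2\bigl((I+C)\ind_{D^e_u}\bigr)_i+(BY_u)_i^2\Bigr\}.
\end{align*}
Sum over $i$, apply the Efron--Stein inequality \eqref{eq:ES}, and remove the
conditioning. This gives
\[
\E S_u^2\le h\lambda^{2(N-u-1)}
\Bigl\{2\sum_{v=1}^u\lambda^{u-v}x_v^2+b^2y_u^2\Bigr\}.
\]
Now $\lambda^{2(N-u-1)}\le4\lambda^{(N-u)/2}=4\lambda^{(N-\ell)/2}\omega_u$.
By \eqref{eq:weights},
\begin{equation}\label{eq:Su}
\E\Bigl(\sum_{u=1}^{N-1}S_u\Bigr)^2
\le4\lambda^{(N-\ell)/2}
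\Bigl(\frac4\kappa\mathcal{X}^2+b^2\mathcal{Y}^2\Bigr).
\end{equation}
From \eqref{eq:S0}, \eqref{eq:Su} and Lemma~\ref{lem:crowd}, there is a
universal $c_1$ such that
\[
(\E S^2)^{1/2}\le c_1b^4\kappa^{-3}\lambda^{(N-\ell)/4}\,\sd\varphi .
\]
Apply Lemma~\ref{lem:identity} to $g-\E g(X_N)$, and use the Cauchy--Schwarz
inequality. As $\lambda\le e^{-\kappa h}$, this proves \eqref{eq:decor} with
$t=h\ell$ and $s=h(N-\ell)$, for $h>0$ and a deterministic start. The case
$t=0$ is then trivial.

For fixed local rules, the transition matrix is $I+hQ+O(h^2)$ as $h\to0$,
where $Q$ is the generator of the continuous-time chain. The joint laws at two
given times therefore converge. Since $c_0$ does not depend on $h$,
\eqref{eq:decor} holds for $h=0$ as well.

Finally, a single shadow born at step zero and Lemma~\ref{lem:cluster}(a) give
the classical contraction estimate: two copies started at Hamming distance $k$
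can be coupled at time $t$ so that their mean distance is at most
$ke^{-\kappa t}$. This also passes to the limit $h=0$. Hence $\pi$ is unique
and
\begin{equation}\label{eq:classical}
d_x(t)\le ne^{-\kappa t}.
\end{equation}
Letting $t\to\infty$ in \eqref{eq:decor} gives the stationary case.
\end{proof}

\section{Convergence to equilibrium}\label{sec:equil}

We return to the time scale of the introduction. If two laws are not nearly
singular, then their common part has a bounded density with respect to each of
them, and Theorem~\ref{thm:decor} says that such a density is forgotten in a
bounded time. The idea of measuring $\chi^2$-distance from a law that itself
evolves, instead of from $\pi$ only, is due to Pedrotti and Salez \cite{PS26}.

\begin{lemma}\label{lem:overlap}
If $d_x(t)<1$, then
\[
d_x(t+s)\le\rho(s)\sqrt{\frac{d_x(t)}{1-d_x(t)}} .
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the law of $X_t$ from $x$, let $d=d_x(t)$, and let $P_s$ be the
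transition matrix over time $s$. Put $\zeta=(\mu\wedge\pi)/(1-d)$. The density
$f=d\zeta/d\mu$ has mean one and is at most $1/(1-d)$, so its variance under
$\mu$ is at most $d/(1-d)$. For any $E\subset\Omega$,
Theorem~\ref{thm:decor} gives
\[
|\zeta P_s(E)-\mu P_s(E)|
=\bigl|\cov\bigl(f(X_t),\ind\{X_{t+s}\in E\}\bigr)\bigr|
\le\tfrac12\rho(s)\sqrt{d/(1-d)} .
\]
The stationary case of that theorem gives the same bound with $\pi$ in place
of $\mu$. Add the two inequalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:cutoff}]
Take $t=t_x(1-\varepsilon)$. By Lemma~\ref{lem:overlap},
$d_x(t+s)\le\rho(s)\varepsilon^{-1/2}$, which is at most $\varepsilon$ once
\[
s\ge\frac4\kappa\log\frac{c_0(1+M)^4}{\kappa^3\varepsilon^{3/2}} .
\]
Rounding up to a multiple of $h$ adds at most one. As
$(1+M)/(\kappa\varepsilon)\ge4$, this proves \eqref{eq:window}. Taking the
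maximum over $x$ gives the same bound for
$\tmix(\varepsilon)-\tmix(1-\varepsilon)$, and the corollary follows with the
help of \eqref{eq:M}.
\end{proof}

For Glauber dynamics, the divergence of the mixing time follows from a
standard argument based on reversibility, in the spirit of Hayes and Sinclair
\cite{HS}. We include it for completeness.

\begin{proposition}\label{prop:lower}
Assume \eqref{eq:D} and $h=0$. Suppose that, for $x$ in the support of $\pi$,
$q_i(\cdot\mid x)$ is the conditional law under $\pi$ of the $i$th spin given
the others. Let $v=\sum_{i}\sum_{\sigma}\var_\pi(\ind\{x_i=\sigma\})>0$. Then,
for every $t$, some $x$ in the support of $\pi$ satisfies
\[
d_x(t)\ge1-\frac{4ne^{2t}}{\kappa v^2}.
\]
\end{proposition}

\begin{proof}
The stationary chain is reversible. For $f=\ind\{x_i=\sigma\}$, the Dirichlet
form is the mean conditional variance of $f$ given the other spins, which is
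at most $\var_\pi f$. By the spectral theorem and Jensen's inequality,
$\cov_\pi(f(X_0),f(X_t))\ge e^{-t}\var_\pi f$. Let $O_x(y)$ be the number of
sites at which $y$ agrees with $x$. Summing over $i$ and $\sigma$, we find an
$x$ in the support of $\pi$ such that
\[
\E_xO_x(X_t)-\pi(O_x)\ge e^{-t}v .
\]
By the contraction estimate, $P_sO_x$ is $e^{-\kappa s}$-Lipschitz in the
Hamming metric. So the martingale $P_{t-s}O_x(X_s)$ has jumps of size at most
$e^{-\kappa(t-s)}$, at total rate at most $n$. It follows that $O_x(X_t)$ has
variance at most $n/(2\kappa)$ from any deterministic start, and hence also
under $\pi$. Apply Chebyshev's inequality under both laws, with the threshold
midway between the two means.
\end{proof}

Together with \eqref{eq:classical}, this shows that the mixing time has order
$\log n$ whenever $\kappa$ and $v/n$ are bounded below.

\section{Applications}\label{sec:appl}

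The first two examples prove Corollary~\ref{cor:glauber}, and the third proves
Proposition~\ref{prop:counter}.

\begin{example}[Pair interactions]\label{ex:pair}
Let
\[
q_i(\sigma\mid x)\propto
\exp\Bigl\{\phi_i(\sigma)+\sum_j\phi_{ij}(\sigma,x_j)\Bigr\},
\]
for arbitrary real functions $\phi_i$ and $\phi_{ij}$, and put
\[
w_{ij}=\max_{\sigma,\sigma',\tau,\tau'}
\bigl|\phi_{ij}(\sigma,\tau)-\phi_{ij}(\sigma',\tau)
-\phi_{ij}(\sigma,\tau')+\phi_{ij}(\sigma',\tau')\bigr| .
\]
Lemma~\ref{lem:dist}(c) gives $C_{ij}\le\tanh(w_{ij}/4)$ and
$H_{ij}\le w_{ij}/4$. Suppose that the row and column sums of the matrix
$(\tanh(w_{ij}/4))$ are at most $1-\kappa$. Then \eqref{eq:D} holds. Since
$\artanh$ is superadditive, the row and column sums of $H$, and hence $M$, are
at most $\artanh(1-\kappa)\le\frac12\log(2/\kappa)$. Theorem~\ref{thm:main}
now gives, with a universal $c'$,
\[
t_x(\varepsilon)-t_x(1-\varepsilon)\le
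\frac{c'}{\kappa}\log\frac{1}{\kappa\varepsilon}.
\]
This bound is free of the degrees, the number of spins and the fields
$\phi_i$.

With spins $\pm1$ and $\phi_{ij}(\sigma,\tau)=J_{ij}\sigma\tau$, we have
$w_{ij}=4|J_{ij}|$. The matrix $J$ need not be symmetric, so this covers
stochastic neural networks with asymmetric couplings, under any of our
updating schemes. For symmetric $J$ with zero diagonal and $h=0$, it covers
Ising models with couplings of either sign, under the condition
$\max_i\sum_j\tanh|J_{ij}|\le1-\kappa$. For the Potts model, $w_{ij}=2|\beta|$
on each edge, and $v=n(1-1/q)$ by symmetry. This proves
Corollary~\ref{cor:glauber}(b). The same conclusion holds for unbounded
$\Delta$, provided that $\Delta\tanh(|\beta|/2)$ stays below a constant less
than one.
\end{example}

\begin{example}[Hard constraints]\label{ex:hard}
For proper colourings, $q_i(\cdot\mid x)$ is uniform on the colours absent
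from the neighbours of $i$. When $q>\Delta$ this is defined for every
$x\in\Omega$, proper or not. Recolouring one neighbour adds at most one
available colour and removes at most one. Therefore $C_{ij}\le1/(q-\Delta)$
for neighbours, and $C_{ij}=0$ otherwise. Thus \eqref{eq:D} holds throughout
Jerrum's range $q>2\Delta$ \cite{Jer}, with $M\le\sqrt{2\Delta}$ and
$v=n(1-1/q)$. This proves Corollary~\ref{cor:glauber}(a). If
$q\ge(2+\delta)\Delta$ with $\delta>0$ fixed, then $\kappa$ is bounded below
and the window is $O(\log\Delta)$. So cutoff persists for all degrees
$\Delta=n^{o(1)}$.

In the hard-core model, an updated site becomes occupied with probability
$z/(1+z)$ if all its neighbours are vacant, and is vacant otherwise. Hence
$C_{ij}\le z/(1+z)$ for neighbours, and \eqref{eq:D} holds when
$z<1/(\Delta-1)$. Under $\pi$, each site is occupied with probability between
$z(1+z)^{-\Delta-1}$ and $z/(1+z)$, so $v/n$ is bounded below. This proves
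Corollary~\ref{cor:glauber}(c).
\end{example}

\begin{example}[An automaton without cutoff]\label{ex:counter}
Let $h=1$, $\mathcal{A}=\{0,1\}$, $n=16^m$ and $r=\sqrt n=4^m$. Take three
groups of $n$ sites, and let $N_1,N_2,N_3$ count the ones in each group. Let
$\psi(k)$ be the distance from $k$ to the complement of the interval
$(r,16r)$. A site of the first, second or third group takes the value one with
probability
\[
\frac12,\qquad \frac{N_2}{4n},\qquad
\frac1n\Bigl[\frac12\min\{N_3,r\}
+\frac1{16}\min\bigl\{\psi(N_2),(N_1-n/2)_+\bigr\}\Bigr],
\]
respectively. The second group acts as a timer. While it passes through
$(r,16r)$, a majority of ones in the first group sets off a burst in the
third. All row and column sums of $C$ are at most $5/8$, and $M\le\sqrt{6n}$
by \eqref{eq:M}.

Under $\pi$, the first group consists of fair coins and the others are zero.
At any time $t\ge1$, the first group has its stationary law and is independent
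of the other two. Hence
\[
d_x(t)=\Prob_x\bigl(N_2(t)+N_3(t)>0\bigr).
\]
We show that, for large $m$,
\begin{equation}\label{eq:plateau}
0.02\le\max_xd_x(t)\le1-2^{-23}\qquad\text{whenever }2.4m\le t\le2.8m .
\end{equation}

For the upper bound, fix any $x$. First, $\E N_2(t)\le4^{2m-t}\to0$. Let $J$
be the number of times $k\ge1$ at which $N_2(k)\in(r,16r)$. Markov's
inequality, applied from the first such time, gives
$\E J\le\sum_{k\ge0}16\cdot4^{-k}<22$. The first group is independent of the
second. So, with probability at least $\E2^{-J}\ge2^{-22}$, we have
$N_1(k)\le n/2$ at all these times. Given any such trajectories of the first
two groups, the mean of $N_3(t)$ is at most $r2^{1-t}\to0$. This proves the
upper bound.

For the lower bound, start from all ones. By Chernoff's inequality, a binomial
variable with mean at least $2^{m/10}$ is within a factor $1\pm m^{-2}$ of its
mean, except with probability $o(1/m)$. Thus $N_2(m-1)=(4+o(1))r$ with high
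probability, and then $\psi(N_2(m-1))\ge r$. Independently,
$N_1(m-1)\ge n/2+r$ with probability tending to $\Prob(\mathcal{N}(0,1)\ge2)
>0.022$. On these two events, $N_3(m)$ has conditional mean at least $r/16$.
The same concentration bound then gives, with high probability,
$N_3(m+k)\ge2^{-k}r/32>0$ for all $0\le k\le1.8m$. This proves
\eqref{eq:plateau}.

For $\varepsilon<2^{-23}$ it follows that
$\tmix(\varepsilon)-\tmix(1-\varepsilon)\ge0.4m-2$, whereas
$\tmix(\varepsilon)=O(m)$ by \eqref{eq:classical}. This proves
Proposition~\ref{prop:counter}.
\end{example}

\appendix

\section{Some elementary inequalities}\label{app}

The Efron--Stein inequality \cite[Theorem 3.1]{BLM} states that, if $Z$ is a
square-integrable function of independent random elements
$\xi_1,\dots,\xi_n$, then
\begin{equation}\label{eq:ES}
\var Z\le\sum_{i=1}^n\E\var\bigl(Z\mid(\xi_j)_{j\ne i}\bigr).
\end{equation}
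We have also used Schur's test: a non-negative matrix whose row and column
sums are at most $a$ has operator norm at most $a$. The remaining facts
compare the two distances between local rules.

\begin{lemma}\label{lem:dist}
Let $p,p'$ be distributions on a finite set.
\begin{enumerate}
\item[(a)] $\tv(p,p')\le\hel(p,p')\le\sqrt{2\tv(p,p')}$.
\item[(b)] If $p,p'\ge\eta$, then $\hel(p,p')\le\tv(p,p')/\sqrt{2\eta}$.
\item[(c)] If $p'\propto pe^{\phi}$ and $\max\phi-\min\phi\le w$, then
$\tv(p,p')\le\tanh(w/4)$ and $\hel(p,p')\le w/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $|p-p'|=|\sqrt p-\sqrt{p'}|(\sqrt p+\sqrt{p'})$. The Cauchy--Schwarz
inequality gives the first bound in (a), and
$(\sqrt p-\sqrt{p'})^2\le|p-p'|$ gives the second. For (b), the same identity
gives $\hel(p,p')^2\le\|p-p'\|_2^2/(4\eta)$. The positive and negative parts
of $p-p'$ each have mass $\tv(p,p')$, so $\|p-p'\|_2^2\le2\tv(p,p')^2$.

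For (c), the log-odds of any event under $p$ and $p'$ differ by at most $w$,
and the logistic function changes by at most $\tanh(w/4)$ on an interval of
length $w$. Finally, along the path $p_s\propto pe^{s\phi}$, $0\le s\le1$, we
have $\|\partial_s\sqrt{p_s}\|_2^2=\frac14\var_{p_s}\phi\le w^2/16$.
\end{proof}

By (a) and the Cauchy--Schwarz inequality, under \eqref{eq:D} a row or column
of $H$ with at most $\Delta$ non-zero entries has sum at most
$\sqrt{2\Delta}$. By (b), $H\le C/\sqrt{2\eta}$ entrywise when the rules are
bounded below by $\eta$. Schur's test now gives \eqref{eq:M}.

\end{document}
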